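\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Hs}{\mathsf H}
\newcommand{\ee}{\mathrm e}
\newcommand{\Mh}{M_{\mathrm h}}
\newcommand{\meff}{m_{\mathrm{eff}}}

\begin{document}

\title[The electron bubble in a quantum fluid]{The electron bubble in a quantum fluid:\\ a many-body derivation and the hydrodynamic\\ lower bound on its mass}
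\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a particle of small mass $m$ that repels the atoms of a three-dimensional quantum fluid at zero temperature. The atoms are bosons or fermions with a hard core and a decaying tail of either sign, and the fluid has pressure $p>0$ and density $\rho$. The cavity model of Ferrell and Kuper, used since the 1950s for positronium and electrons in helium, asserts that the particle lives in an empty ball of radius $R=(\pi/4mp)^{1/5}$. We derive this model from the many-body Hamiltonian as $m\to0$, uniformly in the volume and with no smallness condition on the density or the interaction. The particle costs the energy $(1+o(1))\frac{10\pi}3pR^3$, the fluid around it converges to a uniform medium with a spherical hole, and its excitation spectrum converges to that of the spherical well. We also prove that its effective mass is at least $(1-o(1))\frac{2\pi}3\rho R^3$, the added mass of a sphere in an ideal liquid. In particular the effective mass diverges as the bare mass tends to zero. The proofs combine a local energy inequality for the fluid, the stability of the Faber--Krahn inequality, and a trial state whose phase is the position of the hole corrected by dipolar backflow.
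\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The question}
An electron in liquid helium is repelled by the atoms and is several thousand times lighter than they are. It lowers its zero-point energy by pushing them away. The standard description of this effect goes back to Ferrell \cite{Fe57} and Kuper \cite{Ku61}. One replaces the liquid by a classical continuum with pressure $p$ and surface tension $\sigma$, and minimizes
\[
\frac{\pi^2}{2mr^2}+\frac{4\pi}3\,p\,r^3+4\pi\sigma r^2
\]
over the radius $r$ of an empty ball. Here $m$ is the mass of the particle, and $\hbar$ and the mass of an atom equal $1$. For fixed $p>0$ and $m\to0$ the surface term is of lower order, and the predicted radius and energy are
\begin{equation}\label{eq:R}
R=\Bigl(\frac{\pi}{4mp}\Bigr)^{1/5}\qquad\text{and}\qquad\frac{10\pi}3\,pR^3 .
\end{equation}
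The model makes two further predictions. The particle should absorb light at the transition energies of a spherical well, and such lines have been observed \cite{GA90}. Its inertia should come from the liquid that must flow around the cavity. For an ideal liquid of density $\rho$ this is half of the displaced mass \cite[\S92]{La32},
\begin{equation}\label{eq:Mh}
\Mh=\frac{2\pi}3\,\rho R^3 ,
\end{equation}
and a mass of some hundreds of atoms has indeed been measured \cite{PW72}.

We ask whether these predictions follow from the many-body Schr\"odinger equation. The existing derivations start from a condensate model \cite{Gr62,GR74} or from a density functional \cite{An17}, and thereby assume that the particle sees a classical medium. The same is true of the self-localized states predicted for impurities in cold gases \cite{CT06,BBT13}. This assumption is not harmless. Monte Carlo computations at equal masses find only a modest increase of the mass \cite{AG15}, and a study in one dimension finds that correlations destroy mean-field self-localization except at very strong coupling \cite{ZZ23}.

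\subsection{Results}
We take a fluid of bosons or fermions with a hard core, at any chemical potential where the pressure is positive and the density is unique. The fluid is kept fixed while $m\to0$. All estimates are uniform in the side $L\ge R^2$ of the periodic box, so the thermodynamic limit may be taken first.

\begin{theoremA}[Theorem~\ref{thm:bubble}]
Adding the particle raises the ground state energy by $(1+o(1))\frac{10\pi}3pR^3$. On the scale $R$, and outside an event of stretched exponentially small probability, the atoms near the particle have density $0$ in a ball of radius $R$ and density $\rho$ outside. Relative to the centre of this ball, the particle is asymptotically distributed according to the Dirichlet ground state.
\end{theoremA}

\begin{theoremB}[Theorem~\ref{thm:spectrum}]
Excite the ground state by a function of the position of the particle relative to the centre of the ball. On the energy scale $R^3$, the resulting spectral measure converges to that of the spherical well.
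\end{theoremB}

\begin{theoremC}[Theorem~\ref{thm:mass}]
The effective mass satisfies $\meff\ge(1-o(1))\Mh$. It therefore grows at least like $m^{-3/5}$ as $m\to0$.
\end{theoremC}

Theorems~A and~B establish the cavity model. Theorem~C shows that no fluid in our class, whether superfluid, normal or solid, offers asymptotically less inertia than the ideal liquid.

\subsection{Methods}
\emph{Part~I.} Nothing is known about the ground state of the fluid in this generality, and we use only its pressure. A cube can be cut out of the fluid and refilled at a cost much smaller than its volume. This gives an operator inequality, uniform in $L$, that charges every small cell for the deviation of its density from $\rho$ (Proposition~\ref{prop:local}). An empty cell is charged $p$ times its volume. Since a cell containing an atom is a high barrier for the particle, we are left with a shape optimization problem, which the Faber--Krahn inequality solves. An Agmon estimate then makes defective configurations rarer than any power of $R$.

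\emph{Part~II.} The spectrum follows from a sum rule and a resolvent bound. For the mass, energy asymptotics with an additive error are insufficient, since they say nothing about a second derivative in the momentum. We multiply the exact ground state by a phase $\ee^{ikF}$, where $F$ measures the position of the hole from the positions of the atoms. The barycentre of the hole would give the order $R^3$. Correcting it by a dipole potential summed over the atoms gives the constant in \eqref{eq:Mh}. Wherever the measurement fails, the trial state pays the large factor $1/m\asymp R^5$, and this is why the Agmon estimate is needed.

\subsection{Relation to previous work}
Rigorous work on a mobile impurity in an interacting Bose gas has concentrated on deriving the linear Bogoliubov--Fr\"ohlich model. This was done in a fixed box in the mean-field and Gross--Pitaevskii limits \cite{MS20,LT25}. For the dynamics it was recently extended to volumes much smaller than the cube root of the density \cite{LPS26}. In these regimes the impurity does not empty a region of the gas. For a point impurity in an ideal Fermi gas, an energy bound uniform in the volume is proved in \cite{MoS19}. For the Fr\"ohlich polaron, where the medium is a free field, the effective mass is known to diverge \cite{LS20} and to obey the Landau--Pekar formula \cite{BS24,Br24}. We know of no earlier proof of bubble formation, or of the divergence of the mass, for a continuum fluid of interacting atoms in the thermodynamic limit.

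Several ingredients are borrowed. The cutting and gluing in Section~\ref{sec:fluid} are of the kind used to construct the thermodynamic limit \cite{Ru69}. The variational problem behind \eqref{eq:R} is that of Donsker and Varadhan \cite{DV75} for Brownian motion among traps. There too, stability of the Faber--Krahn inequality yields confinement in a ball \cite{Sz98,Po99}. The dipolar phase is the backflow of Feynman and Cohen \cite{FC56}, and Lemma~\ref{lem:boost} is related to the variational formula for self-diffusion \cite{KV86}. Brooks \cite{Br24} boosts the polaron ground state by a translation covariant centre of the phonon cloud, and reaches the sharp constant by adding a one-body correction to a rough centre. Our estimator has this two-step form. Futakuchi \cite{Fu26} bounds the Pauli--Fierz mass using the local centre of a level set of the field. That paper controls the failure of covariance by Agmon estimates in configuration space, with a window larger than the cloud. We use both devices in Sections~\ref{sec:rare} and~\ref{sec:mass}.

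\subsection{Caveats}
Theorem~C is one-sided. Equality is expected for a superfluid, but we do not prove it. It is not expected under our hypotheses alone, since they allow solids. The pressure is fixed and positive, so we do not treat a liquid at its saturated vapour pressure, where surface tension determines the radius. The results are asymptotic and give no numerical bound at the mass ratio of helium.

\subsection{Organization}
Section~\ref{sec:model} contains the definitions and precise statements. Part~I (Sections~\ref{sec:fluid}--\ref{sec:rare}) proves Theorem~A. Part~II (Sections~\ref{sec:spectrum} and~\ref{sec:mass}) proves Theorems~B and~C. Section~\ref{sec:discussion} lists what remains open.

\section{Model and main results}\label{sec:model}

\subsection{The Hamiltonian}
Let $\Lambda=\R^3/L\Z^3$, and let $|x|$ be the distance from $x$ to $0$. Let $\mathcal F$ be the bosonic or fermionic Fock space over $L^2(\Lambda;\mathbb C^q)$, $q\ge1$. The atoms are at $X=(x_1,\dots,x_N)$ and the particle is at $y$. Spin variables are suppressed. We set
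\[
H_\mu=-\frac12\sum_i\Delta_i+\sum_{i<j}v(|x_i-x_j|)-\mu N,\qquad
H=\frac1{2m}\Bigl(-\Delta_y+\sum_iw(|y-x_i|)\Bigr)+H_\mu ,
\]
on $\mathcal F$ and $L^2(\Lambda)\otimes\mathcal F$ respectively. With the factor $1/2m$ in front of $w$, the scattering length of the particle on a fixed atom does not depend on $m$.

\begin{assumption}\label{ass:pot}
The potentials $v$ and $w$ are measurable.
\begin{itemize}
\item[(i)] $v(r)=+\infty$ for $r\le1$, and $|v(r)|\le C_vr^{-3-\eta}$ for $r>1$, where $0<\eta<1$.
\item[(ii)] $0\le w\le+\infty$, $w\ge w_0>0$ on an interval $[0,b_0]$ with $b_0>0$, and $w=0$ on $(b,\infty)$.
\end{itemize}
\end{assumption}

This covers hard spheres, as well as hard spheres with a van der Waals attraction. The operators are defined by their closed forms, written $H[\Psi]$, on $H^1$ functions of finite potential energy. They act in the closure of these domains. Wave functions thus vanish unless $X$ is \emph{admissible}, meaning that $|x_i-x_j|>1$ for $i\ne j$. In particular $N\le CL^3$, and ground states exist by compactness. Put $E_0=\inf\sigma(H_\mu)$ and $E=\inf\sigma(H)$.

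For $D\subset\Lambda$, let $\En_\mu(D)$ be the infimum of $H_\mu$ over normalized states that vanish unless all atoms are in $D$. For a cube of side $s\le L/2$ this does not depend on $L$. The \emph{pressure} is
\[
p(\mu)=-\lim_{s\to\infty}s^{-3}\En_\mu([0,s]^3).
\]
The limit exists by Lemma~\ref{lem:pressure}. It is nonnegative, nondecreasing and convex in $\mu$. It vanishes for very negative $\mu$ and is positive for large $\mu$.

\begin{assumption}\label{ass:mu}
We fix $\mu$ such that $p:=p(\mu)>0$ and the derivative $\rho:=p'(\mu)$ exists.
\end{assumption}

Convexity gives $\rho>0$, and differentiability excludes at most countably many $\mu$. With $R$ from \eqref{eq:R} we set
\begin{equation}\label{eq:scales}
\kappa=\frac{2p}\pi,\qquad e_*=\frac{10\pi}3p,\qquad K=R^{\eta/25},\qquad\ell=R^{1/5},\qquad\text{so that}\quad\frac1{2m}=\kappa R^5 .
\end{equation}
Let $\psi$ be a normalized ground state of $H$. We write $\PP$ and $\langle\cdot\rangle$ for probabilities and expectations under $|\psi|^2$. \emph{All limits are taken as $m\to0$, equivalently $R\to\infty$, uniformly in $L\ge R^2$ and in the choice of $\psi$.} Constants $C,c>0$ do not depend on $m$, $L$ or $\psi$. Dependence on auxiliary parameters is shown by subscripts.

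\subsection{The centre of the bubble and the effective mass}
Let $\T=\Lambda/R$. Balls and cubes of size $O(K)$ in $\T$ are identified with subsets of $\R^3$. The fluid seen from the particle is the measure
\[
\nu=R^{-3}\sum_i\delta_{\xi_i},\qquad\xi_i=(x_i-y)/R .
\]
Fix a smooth radial probability density $\varphi$ supported in $B(0,\frac12)$. Fix also a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,\rho/4]$ and $\zeta=0$ on $[\rho/2,\infty)$.

\begin{definition}\label{def:Z}
The \emph{centre of the bubble} is $y+RZ$, where
\[
Z=\frac{\int_{|x|<5K}x\,\zeta(\varphi*\nu(x))\,dx}{\int_{|x|<5K}\zeta(\varphi*\nu(x))\,dx},
\]
and $Z=0$ if the denominator vanishes.
\end{definition}

Thus $-Z$ is the position of the particle inside the bubble, in units of $R$. Let $B$ be the open unit ball and $\Delta_B$ its Dirichlet Laplacian. The limiting Hamiltonian and its ground state are
\[
h_*=\kappa(-\Delta_B-\pi^2),\qquad u_*(x)=\frac{\sin\pi|x|}{\sqrt{2\pi}\,|x|}\,1_B(x).
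\]

To define the mass, let $P_{\mathrm f}=-i\sum_i\nabla_i$ and
\[
H(P)=\frac1{2m}\Bigl((P-P_{\mathrm f})^2+\sum_iw(|x_i|)\Bigr)+H_\mu,\qquad E(P)=\inf\sigma(H(P)),\qquad P\in\R^3 .
\]
For $P\in(2\pi/L)\Z^3$, $H(P)$ is the restriction of $H$ to total momentum $P$, written in the coordinates $x_i-y$. Other values of $P$ correspond to twisted boundary conditions for the particle. Let $P_0$ be the total momentum of a ground state of $H$, so that $E(P_0)=E$.

\begin{definition}
The \emph{effective mass} is given by
\[
\frac1\meff=\sup_{|e|=1}\ \limsup_{k\to0}\frac{E(P_0+ke)+E(P_0-ke)-2E(P_0)}{k^2},
\]
with $\meff=\infty$ if the right side is not positive.
\end{definition}

Complex conjugation gives $E(-P)=E(P)$. For bosons, taking the absolute value of a wave function (with a fixed symmetric spin state) gives $E(P)\ge E(0)$. In that case we choose $P_0=0$.

\subsection{Main results}
Assumptions~\ref{ass:pot} and~\ref{ass:mu} are in force from now on.

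\begin{theorem}[The bubble]\label{thm:bubble}
\begin{itemize}
\item[(a)] For small $m$, $\ |E-E_0-e_*R^3|\le CR^3K^{-2}$.
\item[(b)] For every compactly supported Lipschitz function $g$ and every $\epsilon>0$ there is $c_{g,\epsilon}>0$ such that, for small $m$,
\[
\PP\Bigl(\Bigl|\int g(x-Z)\,d\nu(x)-\rho\int_{B^c}g\Bigr|>\epsilon\Bigr)\le\exp(-c_{g,\epsilon}K).
\]
\item[(c)] The law of $-Z$ converges weakly to $u_*^2\,dx$.
\end{itemize}
\end{theorem}

\begin{theorem}[The spectrum]\label{thm:spectrum}
For every bounded continuous $g$ on $\R^3$, the spectral measure of $(H-E)/R^3$ in the vector $g(-Z)\psi$ converges weakly to the spectral measure of $h_*$ in the vector $gu_*$.
\end{theorem}

In the original units the lines are at $(\lambda_j-\pi^2)/(2mR^2)$, where $\lambda_j$ are the Dirichlet eigenvalues of $B$.

\begin{theorem}[The mass]\label{thm:mass}
For every $\epsilon>0$ and all sufficiently small $m$,
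\[
E(P_0+P)+E(P_0-P)-2E(P_0)\le(1+\epsilon)\frac{|P|^2}{\Mh}\qquad\text{for all }P\in\R^3 .
\]
Hence $\meff\ge\Mh/(1+\epsilon)$. For bosons, $0\le E(P)-E(0)\le(1+\epsilon)|P|^2/(2\Mh)$.
\end{theorem}

\begin{remark}
One may add to $H$ a polarization term $\sum_iw_1(|y-x_i|)$ with $|w_1(r)|\le C(1+r)^{-3-\eta}$. It is a translation invariant multiplication operator, bounded uniformly in $L$ because of the hard core, and it is absorbed by the errors below.
\end{remark}

We use the following notation and one standard identity. For a real Lipschitz function $G(y,X)$, symmetric in the atoms, put
\[
\Gamma(G)=\frac1{2m}|\nabla_yG|^2+\frac12\sum_i|\nabla_iG|^2,\qquad\Hs=\frac{H-E}{R^3}\ge0 .
\]
Multiplication by $G$ preserves the form domain. Testing the eigenvalue equation with $G^2\psi$ gives
\begin{equation}\label{eq:ims}
\Hs[G\psi]=R^{-3}\langle\Gamma(G)\rangle .
\end{equation}

\part*{Part I. Energy and shape}

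\section{The local energy of the fluid}\label{sec:fluid}

\subsection{Cutting and gluing}
In an admissible configuration a ball of radius $t$ contains at most $C(1+t)^3$ atoms. Summing over dyadic shells, the absolute interaction of one atom with all others at distance at least $t$ is at most $C(1+t)^{-\eta}$. In particular $H_\mu\ge-(C+\mu)N$.

For a cube $Q$ of side $s\ge4$, let $Q^\pm$ be the concentric cubes of side $s\pm2$. Each layer of unit thickness parallel to $\partial Q$ contains at most $Cs^2$ atoms of $Q^+$. Therefore
\begin{equation}\label{eq:cross}
\#\{i:x_i\in Q^+\setminus Q^-\}\le Cs^2,\qquad
\sum_{i\ne j:\ x_i\in Q^+,\ x_j\notin Q^-}\bigl|v(|x_i-x_j|)\bigr|\le Cs^{3-\eta}.
\end{equation}
In the next two lemmas $\mu$ is an arbitrary point of a compact interval $J$, on which the constants may depend.

\begin{lemma}\label{lem:cut}
Let $4\le s\le L/4$.
\begin{itemize}
\item[(a)] Let $D_1,\dots,D_k$ be cubes of side $s$ and $D_0$ any measurable set, all at mutual distances larger than $1$. Then
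\[
\En_\mu(D_0\cup\dots\cup D_k)\le\sum_{j=0}^k\En_\mu(D_j)+Cks^{3-\eta}.
\]
\item[(b)] Let $Q_1,\dots,Q_k$ be disjoint cubes of side $s$, and let $n_j$ be the number of atoms in $Q_j$. Let $Q_0$ be the complement of their union and $Q_0^+$ its closed $1$-neighbourhood. Then, as forms,
\[
H_\mu\ge\En_\mu(Q_0^+)+\sum_{j=1}^k\sup_{\mu'\in J}\bigl\{\En_{\mu'}(Q_j^+)+(\mu'-\mu)n_j\bigr\}-Cks^{3-\eta}.
\]
The term $\En_\mu(Q_0^+)$ can be omitted on states that have no atom in $Q_0^+$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take almost minimizing states with fixed particle numbers in the sets $D_j$, and (anti)symmetrize their product. The supports are disjoint and the hard core is respected. The energy is thus the sum of the energies plus the interaction between different sets, which is bounded by \eqref{eq:cross}.

(b) Let $f\in C_c^\infty(B)$ be real with $\|f\|_2=1$, and put $g_j=(1_{Q_j}*f^2)^{1/2}$ for $0\le j\le k$. Then $\sum_jg_j^2=1$ and $g_j$ is supported in $Q_j^+$. By Cauchy--Schwarz, $\sum_j|\nabla g_j|^2\le\|\nabla f\|_2^2$. The gradients vanish outside $\bigcup_{j\ge1}(Q_j^+\setminus Q_j^-)$.

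Let $\Psi$ be an $N$-atom state. For each map $\sigma:\{1,\dots,N\}\to\{0,\dots,k\}$ put $\Psi_\sigma=\Psi\prod_ig_{\sigma(i)}(x_i)$. Then $\sum_\sigma|\Psi_\sigma|^2=|\Psi|^2$. The IMS formula and \eqref{eq:cross} give
\[
H_\mu[\Psi]\ge\sum_\sigma H_\mu[\Psi_\sigma]-Cks^2\|\Psi\|^2,
\]
where the form is extended to functions without symmetry.

Call $\sigma^{-1}(j)$ the $j$-th group. On the support of $\Psi_\sigma$, for $j\ge1$, this group lies in $Q_j^+$ and all other groups lie outside $Q_j^-$. By \eqref{eq:cross}, dropping the interactions between different groups costs at most $Cks^{3-\eta}$, and $\bigl||\sigma^{-1}(j)|-n_j\bigr|\le Cs^2$. The function $\Psi_\sigma$ is (anti)symmetric within each group. Hence the energy of group $0$ is at least $\En_\mu(Q_0^+)$, and that of group $j\ge1$ is at least
\[
\En_{\mu'}(Q_j^+)+(\mu'-\mu)|\sigma^{-1}(j)|\qquad\text{for every }\mu'\in J .
\]
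Take the supremum over $\mu'$, replace $|\sigma^{-1}(j)|$ by $n_j$, and sum over $\sigma$. If $\Psi$ has no atom in $Q_0^+$, then group $0$ is empty.
\end{proof}

\begin{lemma}\label{lem:pressure}
The pressure exists, and $|\En_\mu([0,s]^3)+p(\mu)s^3|\le Cs^{3-\eta}$ for $s\ge8$ and $\mu\in J$.
\end{lemma}

\begin{proof}
The function $f(s)=\En_\mu([0,s]^3)$ is nonincreasing, and $-Cs^3\le f(s)\le0$. Apply Lemma~\ref{lem:cut} in a large torus: part (a) to $k^3$ cubes of side $s$, and part (b), with $\mu'=\mu$, to $k^3$ adjacent cubes of side $s-2$. This gives
\[
f(k(s+2))\le k^3\bigl(f(s)+Cs^{3-\eta}\bigr),\qquad f(k(s-2)-4)\ge k^3\bigl(f(s)-Cs^{3-\eta}\bigr).
\]
Letting $k\to\infty$ and using monotonicity,
\[
\frac{f(s)-Cs^{3-\eta}}{(s-2)^3}\le\liminf_{t\to\infty}\frac{f(t)}{t^3}\le\limsup_{t\to\infty}\frac{f(t)}{t^3}\le\frac{f(s)+Cs^{3-\eta}}{(s+2)^3}.
\]
Both outer terms equal $s^{-3}f(s)+O(s^{-\eta})$.
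\end{proof}

\subsection{The cost of a density fluctuation}
We return to the fixed $\mu$ of Assumption~\ref{ass:mu}. Choose $\mu_0<\mu$ with $p(\mu_0)=0$, put $J=[\mu_0,\mu+1]$, and define
\[
I(r)=\max_{\mu'\in J}\bigl\{(\mu'-\mu)r+p(\mu)-p(\mu')\bigr\},\qquad r\ge0 .
\]
Then $I\ge0$ and $I(0)=p$. Given $\epsilon>0$, differentiability yields a small $a>0$ with $p(\mu\pm a)-p(\mu)\le\pm a\rho+a\epsilon$. Taking $\mu'=\mu\pm a$ we obtain
\begin{equation}\label{eq:coercive}
|r-\rho|\le\epsilon+C_\epsilon I(r)\qquad(r\ge0).
\end{equation}

\begin{proposition}\label{prop:local}
Let $\ell$ be large. Let $Q$ be a cube of side $s\le L/4$, partitioned into cells of side $\ell$ that contain $n_1,n_2,\dots$ atoms. Then
\[
H_\mu-E_0\ge\sum_j\ell^3I(n_j/\ell^3)-Cs^3\ell^{-\eta}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:cut}(b) to the cells and use Lemma~\ref{lem:pressure}:
\[
H_\mu\ge\En_\mu(Q_0^+)-ps^3+\sum_j\ell^3I(n_j/\ell^3)-Cs^3\ell^{-\eta}.
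\]
Now apply Lemma~\ref{lem:cut}(a) to $Q_0^+$ and the cube of side $s-6$ concentric with $Q$. It gives $E_0\le\En_\mu(Q_0^+)-ps^3+Cs^{3-\eta}$. Subtract the two inequalities.
\end{proof}

\section{Reduction to one particle in a cavity}\label{sec:reduction}

\subsection{The upper bound}
\begin{lemma}\label{lem:upper}
For large $R$, $\ E\le E_0+e_*R^3+CR^3K^{-2}$.
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_k$ be the cubes of a grid of side $\ell$ that meet $B(0,R+b+2)$. Their total volume is at most $\frac{4\pi}3R^3+CR^2\ell$. Lemma~\ref{lem:cut}(b) with $\mu'=\mu$ and Lemma~\ref{lem:pressure} give
\[
\En_\mu(Q_0^+)\le E_0+\tfrac{4\pi}3pR^3+CR^2\ell+CR^3\ell^{-\eta}.
\]
Put the fluid in $Q_0^+$ and the particle in the Dirichlet ground state of $B(0,R)$. They do not interact, and the particle has energy $\pi^2/(2mR^2)=2\pi pR^3$. The errors are $O(R^3K^{-2})$ by \eqref{eq:scales}.
\end{proof}

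\subsection{The lower bound}
For $t\in\T$, let $Q_t\subset\T$ be a cube centred at $t$, made of cells of side $\ell/R$, with a fixed side between $30K$ and $31K$. Let $X$ be admissible and write $\tau=(t,X)$. Define $\varrho$ on $Q_t$ to be $n/\ell^3$ on each cell that contains $n$ of the points $x_i/R$. Let $A=\{\varrho=0\}$ be the union of the empty cells. For $u\in H^1_0(B(t,K))$ put
\[
h_\tau[u]=\kappa(1-R^{-1/2})\|\nabla u\|^2+c_1R^{1/2}\int_{Q_t\setminus A}|u|^2+\Bigl(\int_{Q_t}I(\varrho)-e_*\Bigr)\|u\|^2,
\]
where $c_1>0$ is fixed in the next proof.

Choose a real $\chi\in C_c^\infty(B(0,K))$ with $\|\chi\|_2=1$ and $\|\nabla\chi\|_2\le C/K$. For a state $\Psi$ define
\[
\Psi_\tau(x)=R^{3/2}\chi(x-t)\Psi(Rx,X).
\]
Let $\int d\tau$ denote integration over $t$ and $X$, with summation over $N$ and the spins. Then $\int\langle\Psi_\tau,\Psi'_\tau\rangle\,d\tau=\langle\Psi,\Psi'\rangle$.

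\begin{proposition}\label{prop:reduction}
For large $R$ and every $\Psi$ in the form domain,
\begin{equation}\label{eq:red0}
R^{-3}(H-E_0)[\Psi]-e_*\|\Psi\|^2\ge\int h_\tau[\Psi_\tau]\,d\tau-CK^{-2}\|\Psi\|^2 .
\end{equation}
Consequently
\begin{equation}\label{eq:red}
\Hs[\Psi]\ge\int h_\tau[\Psi_\tau]\,d\tau-CK^{-2}\|\Psi\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Localizing the particle with the functions $\chi(y/R-t)$ costs $\kappa R^3\|\nabla\chi\|_2^2\le CR^3K^{-2}$. For fixed $t$ and $y$, apply Proposition~\ref{prop:local} to the cube $RQ_t$. It produces the term $R^3\int_{Q_t}I(\varrho)$, with the error $C(KR)^3\ell^{-\eta}=CR^3K^{-2}$.

Next let $Q'\subset\Lambda$ be a cell of side $\ell$ that contains an atom $x_i$. The set $S=Q'\cap B(x_i,b_0)$ has volume at least $c$. Let $f\in H^1(Q')$ have mean $\bar f$. We have
\[
\int_{Q'}|f-\bar f|^2\le C\ell^2\int_{Q'}|\nabla f|^2,\qquad|S||\bar f|^2\le2\int_S|f|^2+2\int_{Q'}|f-\bar f|^2 .
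\]
Since $w(|y-x_i|)\ge w_0$ on $S$, these inequalities imply
\[
\int_{Q'}\bigl(|\nabla f|^2+w(|y-x_i|)|f|^2\bigr)\,dy\ge c\,\ell^{-5}\int_{Q'}|f|^2=cR^{-1}\int_{Q'}|f|^2 .
\]
Use this in every occupied cell on the fraction $R^{-1/2}$ of the particle's energy. In the remaining fraction drop $w\ge0$. Rescaling gives the first two terms of $h_\tau$, with $c_1=c\kappa$. This proves \eqref{eq:red0}, and \eqref{eq:red} follows from Lemma~\ref{lem:upper}.
\end{proof}

We use the following theorem of Brasco, De~Philippis and Velichkov \cite[Main Theorem]{BDV15}. There is $c>0$ such that, for every open $\Omega\subset\R^3$ of finite volume $\frac{4\pi}3a^3$, the lowest Dirichlet eigenvalue satisfies
\begin{equation}\label{eq:FK}
\lambda(\Omega)\ge\frac{\pi^2}{a^2}\bigl(1+c\,\mathcal A(\Omega)^2\bigr),\qquad\mathcal A(\Omega)=\inf_z\frac{|\Omega\,\triangle\,B(z,a)|}{|\Omega|}.
\end{equation}

\begin{lemma}\label{lem:FK}
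For large $R$, $\ h_\tau\ge-CR^{-1/8}$. Moreover, consider a sequence of data $(R,L,\tau)$ with $R\to\infty$ and $\inf\sigma(h_\tau)\to0$. Then there are points $z\in B(t,K+2)$ such that
\begin{equation}\label{eq:shape}
|A\,\triangle\,B(z,1)|\to0,\qquad\int_{Q_t\setminus A}I(\varrho)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By density it suffices to consider normalized $u\in C_c^\infty(B(t,K))$ with $h_\tau[u]\le1$. Since $I\ge0$ and $I(0)=p$, we then have
\[
\|\nabla u\|\le C,\qquad|A|\le C,\qquad\int_{Q_t\setminus A}|u|^2\le CR^{-1/2}.
\]
Put $f=(|u|-R^{-1/8})_+$ and $\Omega=\{f>0\}$. Chebyshev's inequality gives $|\Omega\setminus A|\le CR^{-1/4}$. Also
\[
\bigl\||u|-f\bigr\|^2\le R^{-1/4}|A|+CR^{-1/2}\le CR^{-1/4}.
\]
As $f\in H^1_0(\Omega)$, it follows that $\lambda(\Omega)\le\|\nabla u\|^2+CR^{-1/8}$. Write $|\Omega|=\frac{4\pi}3a^3$. By \eqref{eq:FK} and $\kappa\pi^2=2\pi p$,
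\[
h_\tau[u]+CR^{-1/8}\ge\Bigl[\frac{2\pi p}{a^2}+\frac{4\pi}3pa^3-e_*\Bigr]+\frac{c\,\mathcal A(\Omega)^2}{a^2}+p|A\setminus\Omega|+\int_{Q_t\setminus A}I(\varrho).
\]
The bracket is nonnegative, vanishes only at $a=1$, and tends to infinity as $a\to0$ or $a\to\infty$. This proves the lower bound. If $h_\tau[u]\to0$, all four terms tend to zero. Then $a\to1$, $\mathcal A(\Omega)\to0$ and $|A\triangle\Omega|\to0$, which gives \eqref{eq:shape}. The ball $B(z,1)$ meets $\Omega\subset B(t,K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}(a)]
Combine Lemma~\ref{lem:upper}, inequality \eqref{eq:red0} and Lemma~\ref{lem:FK}, and note that $R^{-1/8}\le K^{-2}$.
\end{proof}

\subsection{Almost minimizers}
Let $\mathcal T$ be the set of real $1$-Lipschitz functions on $\R^3$ that are supported in a unit ball whose centre has norm at most $10K$. For $z\in\T$ put
\[
d(z,X)=\sup_{g\in\mathcal T}\Bigl|R^{-3}\sum_ig(x_i/R-z)-\rho\int_{B^c}g\Bigr| .
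\]
This quantity is small when the fluid has a spherical hole at $z$ and no other macroscopic defect within distance $10K$.

\begin{lemma}\label{lem:almost}
Let $U$ be a normalized eigenfunction of $h_*$ with eigenvalue $\omega$, extended by zero. For every $\epsilon>0$ there is $\delta>0$ such that the following holds for large $R$. If $\|u\|=1$ and $h_\tau[u]\le\delta$, then there are $z\in\T$ and $\alpha\in\mathbb C$, $|\alpha|=1$, with
\begin{itemize}
\item[(i)] $d(z,X)\le\epsilon$;
\item[(ii)] $\|u-\alpha u_*(\cdot-z)\|\le\epsilon$;
\item[(iii)] $|\langle U(\cdot-z),f\rangle|^2\le\bigl(\frac1{1+\omega}+\epsilon\bigr)\bigl(h_\tau[f]+\|f\|^2\bigr)$ for all $f\in H^1_0(B(t,K))$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $R\to\infty$ and $h_\tau[u]\to0$. Take $z$ from Lemma~\ref{lem:FK}. We show that (i)--(iii) hold along a subsequence.

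\emph{Step 1: the density.} Let $g\in\mathcal T$, so that $g(\cdot-z)$ is supported in a unit ball $B'\subset Q_t$. The cells have diameter $O(\ell/R)$ and $\varrho\le C$. Hence
\[
R^{-3}\sum_ig(x_i/R-z)=\int g(x-z)\varrho(x)\,dx+O(\ell/R).
\]
By \eqref{eq:coercive}, for every $\epsilon'>0$,
\[
\int_{B'}\bigl|\varrho-\rho1_{B(z,1)^c}\bigr|\le\rho|A\,\triangle\,B(z,1)|+\epsilon'|B|+C_{\epsilon'}\int_{Q_t\setminus A}I(\varrho).
\]
The right side does not depend on $B'$. So \eqref{eq:shape} gives $d(z,X)\to0$.

\emph{Step 2: compactness.} Let $f$ be any sequence with $\|f\|$ and $h_\tau[f]$ bounded. It is bounded in $H^1(\R^3)$. By H\"older's and Sobolev's inequalities,
\[
\int_{B(z,1)^c}|f|^2\le CR^{-1/2}+|A\setminus B(z,1)|^{2/3}\|f\|_6^2\to0 .
\]
By Rellich's theorem, a subsequence of $f(\cdot+z)$ converges in $L^2(\R^3)$ and weakly in $H^1$. The limit $f_\infty$ vanishes outside $B$, so it lies in $H^1_0(B)$. By \eqref{eq:shape}, $\int_{Q_t}I(\varrho)-e_*\to-2\pi p=-\kappa\pi^2$. Therefore $h_*[f_\infty]\le\liminf h_\tau[f]$.

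\emph{Step 3: conclusion.} For $f=u$ the limit is normalized and has $h_*$-energy zero. It thus equals $\alpha u_*$, which gives (ii). Suppose that (iii) fails infinitely often along this subsequence. Normalize the violating functions by $h_\tau[f]+\|f\|^2=1$. They satisfy $\|f\|^2\le2$ by Lemma~\ref{lem:FK}. Their limit has $h_*[f_\infty]+\|f_\infty\|^2\le1$ and $|\langle U,f_\infty\rangle|^2\ge\frac1{1+\omega}+\epsilon$. This contradicts the spectral theorem.
\end{proof}

\section{Defective bubbles are rare}\label{sec:rare}

\subsection{The Agmon estimate}
For $0<\epsilon\le\frac12$ define
\[
\Phi(y,X)=\inf_{z\in\T}\max\Bigl\{\frac{d(z,X)}\epsilon,\ \frac{|y/R-z|}K\Bigr\}.
\]
This function is symmetric in the atoms and depends only on the relative positions $x_i-y$. As an infimum of suprema of uniformly Lipschitz functions, it is Lipschitz in each $N$-atom sector.

In an admissible configuration, at most $CR^3$ atoms contribute to a sum $R^{-3}\sum_ig(x_i/R-z)$ with $g\in\mathcal T$. Each of them has a gradient of size at most $R^{-4}$. Hence, almost everywhere on the admissible set,
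\begin{equation}\label{eq:gradPhi}
|\nabla_y\Phi|\le\frac1{KR},\qquad\sum_i|\nabla_i\Phi|^2\le C\epsilon^{-2}R^{-5}.
\end{equation}

\begin{proposition}\label{prop:agmon}
For every $0<\epsilon\le\frac12$ there is $c_\epsilon>0$ such that $\PP(\Phi\ge2)\le2\exp(-c_\epsilon K)$ for large $R$.
\end{proposition}

\begin{proof}
\emph{Step 1: an operator inequality.} Take $\delta$ from Lemma~\ref{lem:almost} with $U=u_*$. For normalized $u$ we claim that
\[
h_\tau[u]-\delta\int1_{\{\Phi(Rx,X)>1\}}|u(x)|^2\,dx\ge-\frac\delta4-CR^{-1/8}.
\]
This is clear if $h_\tau[u]>\delta$. Otherwise take $z$ from Lemma~\ref{lem:almost}. By (i), $\Phi(Rx,X)\le1$ for $x\in B(z,1)$. By (ii), the integral is then at most $\epsilon^2\le\frac14$, and the claim follows from Lemma~\ref{lem:FK}. Inserting the claim in \eqref{eq:red} gives, for large $R$,
\begin{equation}\label{eq:margin}
\Hs\ge\delta\bigl(1_{\{\Phi>1\}}-\tfrac12\bigr).
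\end{equation}

\emph{Step 2: the weight.} Following Agmon \cite{Ag82}, put
\[
f=\gamma K\min\{(\Phi-1)_+,1\},\qquad\gamma^2=\frac{\delta}{8\kappa}.
\]
By \eqref{eq:gradPhi}, for large $R$,
\[
R^{-3}\Gamma(f)\le\gamma^2\bigl(\kappa+C_\epsilon K^2R^{-8}\bigr)1_{\{\Phi>1\}}\le\tfrac\delta4\,1_{\{\Phi>1\}}.
\]
Apply \eqref{eq:ims} to $G=\ee^f$ and use \eqref{eq:margin}. Since $f=0$ on $\{\Phi\le1\}$, we obtain
\[
\tfrac14\bigl\langle\ee^{2f}1_{\{\Phi>1\}}\bigr\rangle\le\tfrac12\PP(\Phi\le1)\le\tfrac12 .
\]
Finally, $f=\gamma K$ on $\{\Phi\ge2\}$.
\end{proof}

\subsection{Properties of the centre}
\begin{lemma}\label{lem:centre}
There is $0<\epsilon_0\le\frac12$ such that the following holds for $\epsilon\le\epsilon_0$ and large $R$. Suppose that $d(z,X)<4\epsilon$ and that $\bar z=z-y/R$ satisfies $|\bar z|<4K$. Then:
\begin{itemize}
\item[(a)] $|Z-\bar z|\le C\epsilon$.
\item[(b)] For each fixed compactly supported Lipschitz function $g$,
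\[
\Bigl|\int g(x-Z)\,d\nu(x)-\rho\int_{B^c}g\Bigr|\le C_g\epsilon .
\]
\item[(c)] Near this configuration $Z$ is a smooth function of the $\xi_i$. For every unit vector $e$,
\[
\sum_i\nabla_{\xi_i}(e\cdot Z)=e,\qquad\sum_i|\nabla_{\xi_i}Z|^2\le CR^{-3}.
\]
\end{itemize}
The constants do not depend on $\epsilon$. Such a point $z$ exists whenever $\Phi<4$.
\end{lemma}

\begin{proof}
(a) Let $\varrho_*=\varphi*(\rho1_{B^c})$. It is radial, vanishes for $|x|\le\frac12$, and equals $\rho$ for $|x|\ge\frac32$. The relevant translates of $\varphi$ are fixed multiples of elements of $\mathcal T$, so
\[
|\varphi*\nu(x)-\varrho_*(x-\bar z)|\le C\epsilon\qquad\text{for }|x-\bar z|\le10K .
\]
For small $\epsilon_0$ it follows that $\zeta(\varphi*\nu)$ equals $1$ on $B(\bar z,\frac12)$ and vanishes on $B(0,6K)\setminus B(\bar z,\frac32)$. On $B(\bar z,\frac32)$ it differs by $O(\epsilon)$ from the radial function $\zeta(\varrho_*(\cdot-\bar z))$. Its barycentre is therefore $\bar z+O(\epsilon)$.

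(b) By a partition of unity, $g(\cdot+\bar z-Z)$ is a sum of at most $C_g$ elements of $\mathcal T$. So the integral against $\nu$ equals $\rho\int_{B^c}g(x+\bar z-Z)\,dx+O(C_g\epsilon)$. Now use (a).

(c) The hypotheses are open conditions. In a neighbourhood, the denominator $D$ in Definition~\ref{def:Z} is at least $|B(0,\frac12)|$, and the integrands vanish near the sphere $|x|=5K$. Hence $Z$ is smooth. A small common translation of all $\xi_i$ translates $Z$ by the same vector, which is the first identity. Further,
\[
\nabla_{\xi_i}(e\cdot Z)=\frac1{DR^3}\int_{B(\bar z,3/2)}e\cdot(x-Z)\,\zeta'(\varphi*\nu(x))\,\nabla\varphi(\xi_i-x)\,dx .
\]
This is $O(R^{-3})$ and vanishes unless $|\xi_i-\bar z|\le2$. There are at most $CR^3$ such atoms, because $d(z,X)\le2$ implies $\nu(B(\bar z,3))\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}(b) and (c)]
Part (b) follows from Proposition~\ref{prop:agmon} and Lemma~\ref{lem:centre}(b).

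For (c), fix $\epsilon\le\epsilon_0$ and take $\delta$ from Lemma~\ref{lem:almost}. Call $\tau$ \emph{regular} if $\psi_\tau\ne0$ and $h_\tau[\psi_\tau]\le\delta\|\psi_\tau\|^2$. By \eqref{eq:red}, $\int h_\tau[\psi_\tau]\,d\tau\le CK^{-2}$. Since $h_\tau\ge-CK^{-2}$, Markov's inequality gives
\begin{equation}\label{eq:irregular}
\int_{\tau\text{ not regular}}\|\psi_\tau\|^2\,d\tau\le\frac C{\delta K^2}.
\end{equation}
For regular $\tau$, apply Lemma~\ref{lem:almost} to $\psi_\tau/\|\psi_\tau\|$. By Lemma~\ref{lem:centre}(a), $-Z(Rx,X)=x-z+O(\epsilon)$ for $x\in B(z,1)$. Thus, for bounded Lipschitz $g$,
\begin{equation}\label{eq:regular}
\bigl\|(g(-Z)\psi)_\tau-\alpha\|\psi_\tau\|\,(gu_*)(\cdot-z)\bigr\|\le C_g\epsilon\|\psi_\tau\| .
\end{equation}
Integrate the squared norms over $\tau$, let $R\to\infty$, and then let $\epsilon\to0$. This gives $\langle|g(-Z)|^2\rangle\to\int|g|^2u_*^2$ for all bounded Lipschitz $g$, which implies weak convergence.
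\end{proof}

\part*{Part II. Spectrum and inertia}

In this part $\beta$ is a fixed smooth function with $0\le\beta\le1$, $\beta=1$ on $[0,2]$ and $\beta=0$ on $[3,\infty)$. If a function is smooth on the open set $\{\Phi<4\}$, its product with $\beta(\Phi)$ extends by zero to a Lipschitz function in each $N$-atom sector.

\section{The excitation spectrum; proof of Theorem~\ref{thm:spectrum}}\label{sec:spectrum}

Choose an orthonormal eigenbasis of $h_*$ consisting of spherical Bessel functions times real spherical harmonics. Let $U$ be one of its elements and $\omega$ its eigenvalue. The formulas for $U$ and $u_*$ extend analytically across $\partial B$. Both radial factors vanish there, that of $u_*$ to first order. Hence $U=gu_*$ with a real $g\in C_c^\infty(\R^3)$. We first show that the spectral measure of $\Hs$ in $g(-Z)\psi$ converges to $\delta_\omega$.

\emph{Step 1: the mean.} Take $\Phi$ with $\epsilon=\epsilon_0$, and put $G=\beta(\Phi)g(-Z)$ and $\phi=G\psi$. By Proposition~\ref{prop:agmon} and Theorem~\ref{thm:bubble}(c), $\|\phi-g(-Z)\psi\|\to0$ and $\|\phi\|\to1$. On $\{\Phi<2\}$, Lemma~\ref{lem:centre}(c) gives
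\[
\nabla_yG=R^{-1}(\nabla g)(-Z),\qquad\sum_i|\nabla_iG|^2\le C_gR^{-5}.
\]
Elsewhere on the admissible set, $\Gamma(G)\le C_gR^3$ by the same lemma and \eqref{eq:gradPhi}. So \eqref{eq:ims}, Proposition~\ref{prop:agmon} and Theorem~\ref{thm:bubble}(c) yield
\begin{equation}\label{eq:mean}
\Hs[\phi]\to\kappa\int|\nabla g|^2u_*^2=h_*[gu_*]=\omega .
\end{equation}

\emph{Step 2: the resolvent.} Fix $\epsilon\le\epsilon_0$ and define regular $\tau$ as above, with $\delta$ chosen for this $U$. Let $\Psi$ be in the form domain. For regular $\tau$, \eqref{eq:regular} and Lemma~\ref{lem:almost}(iii) give
\[
\bigl|\langle(g(-Z)\psi)_\tau,\Psi_\tau\rangle\bigr|\le\|\psi_\tau\|\Bigl[\Bigl(\frac1{1+\omega}+\epsilon\Bigr)^{1/2}\bigl(h_\tau[\Psi_\tau]+\|\Psi_\tau\|^2\bigr)^{1/2}+C_g\epsilon\|\Psi_\tau\|\Bigr].
\]
For the other $\tau$ use the bound $\|g\|_\infty\|\psi_\tau\|\|\Psi_\tau\|$. We have $h_\tau+1\ge0$ for every $\tau$. Cauchy--Schwarz in $\tau$, together with \eqref{eq:red} and \eqref{eq:irregular}, therefore gives, for large $R$ and all $\Psi$,
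\[
|\langle g(-Z)\psi,\Psi\rangle|\le\bigl((1+\omega)^{-1/2}+C_g\epsilon\bigr)\bigl(\Hs[\Psi]+\|\Psi\|^2\bigr)^{1/2}.
\]
By duality, and since $\epsilon$ is arbitrary,
\begin{equation}\label{eq:resolvent}
\limsup\,\langle\phi,(\Hs+1)^{-1}\phi\rangle\le(1+\omega)^{-1}.
\end{equation}

\emph{Step 3: concentration.} Let $\sigma$ be the spectral measure of $\Hs$ in $\phi$. Then
\[
\int\frac{(s-\omega)^2}{(1+s)(1+\omega)^2}\,d\sigma(s)=\int\Bigl[\frac1{1+s}-\frac1{1+\omega}+\frac{s-\omega}{(1+\omega)^2}\Bigr]d\sigma(s).
\]
The left side is nonnegative, and the right side is at most $o(1)$ by \eqref{eq:mean} and \eqref{eq:resolvent}. Thus $\sigma\to\delta_\omega$ weakly. It follows that
\[
\|(f(\Hs)-f(\omega))\,g(-Z)\psi\|\to0\qquad\text{for every bounded continuous }f .
\]

\emph{Step 4: general $g$.} Let $g_ju_*$ run through the eigenbasis. By Theorem~\ref{thm:bubble}(c), the vectors $g_j(-Z)\psi$ are asymptotically orthonormal. Step~3 then proves the theorem for finite linear combinations $g'$ of the $g_j$. For bounded continuous $g$ we have $\|(g-g')(-Z)\psi\|\to\|(g-g')u_*\|$, and this limit can be made arbitrarily small. \qed

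\section{The backflow estimator; proof of Theorem~\ref{thm:mass}}\label{sec:mass}

\subsection{The boost}
Let $\psi$ be a ground state with total momentum $P_0$. In relative coordinates it corresponds to a normalized ground state $\phi_0$ of $H(P_0)$.

\begin{lemma}\label{lem:boost}
Let $F$ be a real, symmetric, Lipschitz function of the relative positions $x_i-y$. For every unit vector $e$ and every $k\in\R$,
\[
E(P_0+ke)+E(P_0-ke)-2E(P_0)\le k^2\Bigl\langle\frac1m\Bigl|e-\sum_i\nabla_iF\Bigr|^2+\sum_i|\nabla_iF|^2\Bigr\rangle .
\]
\end{lemma}

\begin{proof}
Use $\ee^{\pm ikF}\phi_0$ as trial states for $H(P_0\pm ke)$. The phase leaves the potential energy unchanged. It replaces $-i\nabla_i$ by $-i\nabla_i\pm k\nabla_iF$, and $P_0\pm ke-P_{\mathrm f}$ by $P_0-P_{\mathrm f}\pm k(e-\sum_i\nabla_iF)$. When the two energies are added, the terms linear in $k$ cancel.
\end{proof}

\subsection{The estimator}
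Fix $S\ge2$ and a unit vector $e$. Choose $\theta\in C_c^\infty(\R^3)$ of the form $(e\cdot x)\theta_0(|x|)$, with $\theta_0$ independent of $e$, such that
\[
\theta(x)=-\frac3{4\pi\rho}\,\frac{e\cdot x}{|x|^3}\,\beta\Bigl(\frac{|x|}S\Bigr)\qquad\text{for }|x|\ge1 .
\]
We use the divergence theorem, the harmonicity of the dipole, and the identity $\int_{\partial B}(e\cdot x)\,x=\frac{4\pi}3e$. They give
\begin{equation}\label{eq:dipole}
\rho\int_{B^c}\nabla\theta=e,\qquad\rho\int_{B^c}|\nabla\theta|^2=\frac3{2\pi\rho}+O(S^{-3}).
\end{equation}

Let $\epsilon\le\epsilon_0$. On $\{\Phi<4\}$ define
\[
Y=e\cdot Z+\int\theta(x-Z)\,d\nu(x),\qquad\text{and put}\qquad F=R\,\beta(\Phi)\,Y .
\]
A small common translation of the $\xi_i$ leaves the integral unchanged. By Lemma~\ref{lem:centre}(c), therefore,
\begin{equation}\label{eq:cov}
\sum_i\nabla_{\xi_i}Y=e .
\end{equation}
The chain rule gives
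\[
\nabla_{\xi_i}Y=R^{-3}\nabla\theta(\xi_i-Z)+(\nabla_{\xi_i}Z)^{\mathsf T}\Bigl(e-\int\nabla\theta(x-Z)\,d\nu(x)\Bigr).
\]
By Lemma~\ref{lem:centre}(b) and the first identity in \eqref{eq:dipole}, the last bracket has size at most $C_S\epsilon$. Thus the correction almost cancels the sensitivity of $Z$ to the atoms at the wall of the bubble. The first term satisfies
\[
\sum_iR^{-6}|\nabla\theta(\xi_i-Z)|^2=R^{-3}\int|\nabla\theta(x-Z)|^2\,d\nu(x).
\]
Apply Lemma~\ref{lem:centre}(b) to $|\nabla\theta|^2$, and use Lemma~\ref{lem:centre}(c) for the second term. On $\{\Phi<4\}$ we obtain
\begin{equation}\label{eq:fluct}
\sum_i|\nabla_{\xi_i}Y|^2\le R^{-3}\Bigl(\frac3{2\pi\rho}+CS^{-3}+C_S\epsilon\Bigr).
\end{equation}

\subsection{Conclusion}
On $\{\Phi<2\}$ we have $\nabla_iF=\nabla_{\xi_i}Y$. There the term with $1/m$ in Lemma~\ref{lem:boost} vanishes by \eqref{eq:cov}, and the other term is bounded by \eqref{eq:fluct}.

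On $\{2\le\Phi<4\}$ we have $|Y|\le C_SK$. Since $\sum_i\nabla_iF=-\nabla_yF$, the bounds \eqref{eq:gradPhi}, \eqref{eq:cov} and \eqref{eq:fluct} give, on admissible configurations,
\[
\Bigl|\sum_i\nabla_iF\Bigr|\le C_S,\qquad\sum_i|\nabla_iF|^2\le C_{S,\epsilon}K^2R^{-3}.
\]
On $\{\Phi>3\}$, $F$ vanishes. So the integrand in Lemma~\ref{lem:boost} is at most $C_{S,\epsilon}R^5$ on all of $\{\Phi\ge2\}$. By Proposition~\ref{prop:agmon},
\[
E(P_0+ke)+E(P_0-ke)-2E(P_0)\le\frac{k^2}{R^3}\Bigl(\frac3{2\pi\rho}+CS^{-3}+C_S\epsilon+C_{S,\epsilon}R^8\ee^{-c_\epsilon K}\Bigr),
\]
uniformly in $k$, $e$ and $L\ge R^2$. Choose $S$ large, then $\epsilon$ small, then $R$ large. The last term tends to zero because $K=R^{\eta/25}$. Since $3/(2\pi\rho R^3)=1/\Mh$, this proves the first assertion of Theorem~\ref{thm:mass}. The assertion for bosons follows from $E(-P)=E(P)\ge E(0)$. \qed

\section{Discussion}\label{sec:discussion}

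\subsection{Why the ideal liquid appears}
The proof never uses a hydrodynamic description of the fluid. The added mass enters through the choice of $\theta$. One minimizes $\rho\int_{B^c}|\nabla\theta|^2$ under the first constraint in \eqref{eq:dipole}, and Cauchy--Schwarz against the dipole shows that the infimum is $3/(2\pi\rho)$. This is the variational problem for potential flow past a sphere. It involves only the macroscopic density, which explains why the bound is the same for all fluids. In a solid, the atoms far from the bubble should carry more information about its position, and the mass should be much larger.

\subsection{Open problems}
The main remaining problem is the matching upper bound $\meff\le(1+o(1))\Mh$ for a Bose liquid, for instance the dilute hard-sphere gas. It would need control of the low-lying excitations of the fluid, which the pressure alone does not provide. A second problem is the surface term in the energy, and with it the regime $p\to0$. Our error $O(R^{3-2\eta/25})$ is too large to detect it.

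\end{document}
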